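\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Mo}{\mathcal M}
\newcommand{\Lb}{\overline L}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title[Hurwitz zeta values and arithmetic intersections]{Hurwitz zeta values and arithmetic intersections on moduli spaces of cyclic coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Heights of spaces of cyclic coverings of the sphere}
Consider the cyclic covering $y^d=\prod_{i=1}^n(w-z_i)^{m_i}$ of the sphere, where $0<m_i<d$ and $\sum m_i=2d$. Such coverings are parametrized by the moduli space $\Mo_{0;n}$ of their branch points, of dimension $N=n-3$. The form $dw/y$ spans a rank one summand of the Hodge bundle. With $\mu_i=m_i/d$, the square of its $L^2$-norm is a constant multiple of
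\[
A_\mu(z)=\frac1\pi\int_\C\ \prod_{i=1}^n|w-z_i|^{-2\mu_i}\,d^2w .
\]
This integral converges for all real \emph{weights} $\mu$ with $0<\mu_i<1$ and $\sum\mu_i=2$. Up to the factor $\pi$, it is the area of a flat sphere with cone angles $2\pi(1-\mu_i)$.

Ekedahl, Lando, Shapiro and Vainshtein \cite{ELSV} expressed the degree of a space of coverings as an integral of tautological classes. Moduli spaces of curves are defined over $\Z$ and the Hodge bundle carries a metric, so besides the degree there is a second invariant: the \emph{height}, or arithmetic self-intersection number. Closed formulas for heights in dimension above one are rare, and they usually require a large symmetry group or a Shimura variety. We show that the heights of the spaces above are integrals of tautological classes, in every dimension and for all real weights.

For $I\subset\{1,\dots,n\}$ put $\mu_I=\sum_{i\in I}\mu_i$. Call $I$ \emph{short} if $\mu_I<1$ and \emph{long} if $\mu_I>1$. The \emph{walls} $\mu_I=1$ cut the set of weights into open \emph{chambers}, whose points are called \emph{generic}. For generic $\mu$, each boundary divisor of the scheme $\M_{0;n}$ over $\Z$ is the image $\delta_I$ of the gluing map
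\[
\iota_I\colon \M_{0;I\cup\bullet}\times\M_{0;I^c\cup\bullet}\to\M_{0;n}
\]
for a unique short $I$ with $|I|\ge2$. Choose real numbers $a_{ij}=a_{ji}$, $i\ne j$, with $\sum_ja_{ij}=\mu_i$. Put $a_I=\sum_{\{i,j\}\subset I}a_{ij}$, $z_{ij}=z_i-z_j$, and
\[
D=\sum_{I\text{ short}}a_I\delta_I,\qquad
g=-\frac12\log A_\mu-\sum_{i<j}a_{ij}\log|z_{ij}|.
\]
The function $g$ is M\"obius invariant, and it is a Green function for $D$ (Lemma~\ref{green}). The class $\Lb_\mu$ of the pair $(D,g)$ does not depend on $a$. For rational weights it is a model over $\Z$ of the metrized Hodge summand. Let $L$ be the class of $D$, and put
\[
V(\mu)=\int_{\M_{0;n}}L^N,\qquad H(\mu)=\Lb_\mu^{\,N+1}.
\]

Let $\zeta(s,x)$ be the Hurwitz zeta function, $\zeta'$ its derivative in $s$, and $h_k=1+\frac12+\dots+\frac1k$, $h_0=0$. Define
\[
Z_k(x)=\zeta'(-k,x)-(-1)^k\zeta'(-k,1-x)+2h_k\,\zeta(-k,x).
\]
By Lerch's formula, $Z_0=\log\gamma$, where $\gamma(x)=\Gamma(x)/\Gamma(1-x)$. For $k\ge1$ the function $Z_k$ extends continuously to $[0,1]$. Put $R_0=\sum_iZ_0(\mu_i)$ and, for $k\ge1$,
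\[
R_k=-Z_k(0)\,\kappa_k+\sum_{i=1}^nZ_k(\mu_i)\,\psi_i^k
-\sum_{\substack{I\text{ short}\\|I|\ge2}}Z_k(\mu_I)\ \iota_{I*}\!\!\sum_{j+l=k-1}\!\!\psi^j(-\psi')^l .
\]
Here $\psi'$ and $\psi$ are the cotangent classes at the node on the first and on the second factor, and $\kappa_k$ is the push-forward of $\psi_{n+1}^{k+1}$ from $\M_{0;n+1}$.

\begin{theorem}\label{main}
For every $n\ge3$ and all generic weights $\mu$,
\begin{equation}\label{eq:main}
H(\mu)=\frac12\int_{\M_{0;n}}\frac{h_1+\dots+h_N+R_0-R_1+R_2-\cdots}{1-L}.
\end{equation}
The right-hand side extends continuously to all weights.
\end{theorem}

The class $R_k$ has the shape of the Mumford--Chiodo formula \cite{Mu,C} for $k!\operatorname{ch}_k$, with $\zeta(-k,x)=-B_{k+1}(x)/(k+1)$ replaced by $Z_k(x)$. Formula \eqref{eq:main} is exact: no contribution of bad primes is left undetermined. On the walls the metric acquires cusps, and there we define $H$ by continuity.

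The theorem applies in particular to the weights of all Deligne--Mostow ball quotients, including the non-arithmetic ones. It falls short of an arithmetic analogue of \cite{ELSV} on $\M_{g;n}$ for $g>0$: the covering curves have arbitrarily large genus, but only cyclic coverings and rank one Hodge summands are treated.

\subsection{The period mapping}
The Lyashko--Looijenga mapping of \cite{ELSV} takes a function to its critical values. For a polynomial with derivative $\prod(w-z_i)^{k_i}$, the differences of these values are the integrals of the derivative from $z_i$ to $z_j$. Its role is played here by the mapping given by the same integrals with exponents $-\mu_i$. We use the following result of Deligne and Mostow \cite{DM}; see also \cite{T}. Fix three of the points, say $z_p,z_q,z_r$. Locally on $\Mo_{0;n}$ there are holomorphic periods $f_0,\dots,f_N$ such that
\begin{equation}\label{eq:periods}
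A_\mu=|f_0|^2-|f_1|^2-\dots-|f_N|^2,
\end{equation}
and $(f_0:\dots:f_N)$ is a local biholomorphism to the unit ball. Hence $\omega=-\frac i{2\pi}\partial\bar\partial\log A_\mu$ is a complex hyperbolic K\"ahler form. Its volume form is explicit. Put
\[
dm=|z_{pq}z_{qr}z_{rp}|^2\prod_{i\ne p,q,r}\frac{d^2z_i}\pi .
\]

\begin{lemma}\label{jac}
For generic $\mu$,
\[
\omega^N=N!\,e^{-R_0}\,A_\mu^{-N-1}\prod_{i<j}|z_{ij}|^{-2(\mu_i+\mu_j)}\,dm .
\]
\end{lemma}

This is a Hermitian version of Varchenko's determinant formula \cite{V}. We need the exact constant, so a proof is given in the Appendix.

\subsection{Outline of the proof}
We let the weights vary. The derivative of $H$ is a sum of heights of boundary divisors and of the integral of $dg$ against $\omega^N$. By Lemma~\ref{jac}, the same integral appears in the derivative of the ordinary volume $V$. Eliminating it gives a differential equation that expresses $dH$ through heights with fewer points. It resembles Schl\"afli's formula for the volume of a simplex.

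We then show that $H$ does not jump across the walls, and that it tends to zero as one weight tends to $1$. These three properties determine $H$ by induction on $n$. Finally, we verify them for the right-hand side of \eqref{eq:main}. The differential equation uses only the relation $Z_k'=kZ_{k-1}$. The other two properties use the symmetry of $Z_k$ and its values at $0$ and $1$.

\subsection{Previous research}
The geometry of $\omega$ is due to Picard, Deligne and Mostow \cite{DM}, and Thurston \cite{T}. McMullen \cite{Mc} computed the volumes $V(\mu)$, and Koziarz and Nguyen \cite{KN} expressed them as intersection numbers on $\M_{0;n}$.

Bost and K\"uhn \cite{Ku} found the heights of modular curves. Maillot and R\"ossler \cite{MR} conjectured a general relation between arithmetic Chern classes of Hodge bundles and derivatives of $L$-functions at negative integers. K\"ohler \cite{Ko} derived relations of this kind for abelian schemes from the arithmetic Lefschetz formula. The combination of $\zeta'$ and $h_k\zeta$ in $Z_k$ is the one that appears in those works. Heights of Shimura varieties have been computed by automorphic methods; see \cite{BH} for unitary groups and \cite{JP} for abelian surfaces.

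The closest earlier work is that of Andreasson and Berman \cite{AB}. They expressed the canonical height of the line with three weighted points through the Hurwitz zeta function, using limits of Dotsenko--Fateev integrals. Up to normalization of the metric, their result in the hyperbolic range is the case $n=4$ of Theorem~\ref{main}. To our knowledge, for $n\ge5$ no formula was known for general weights. The proof below uses neither automorphic forms nor analytic torsion.

\section{Calculations}

\subsection{The formula as a sum over short sets}
For a short set $I$, let $\mu^I$ be the weights obtained by merging the points of $I$ into one point $\bullet$ of weight $\mu_I$. For $I=\varnothing$ this means adding a point of weight zero, and the class $L$ is then pulled back from $\M_{0;n}$. For weights $\nu=(\nu_\bullet,\nu_1,\dots,\nu_{M+2})$ put
\[
W_j(\nu)=\int_{\M_{0;M+3}}\psi_\bullet^{\,j}L^{M-j}\quad(0\le j\le M),\qquad W_j(\nu)=0\quad(j>M).
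\]
In particular, $W_M=1$. On $\delta_I$ the class $L$ is pulled back from the second factor (Lemma~\ref{restr}), so only $l=|I|-2$ contributes to the boundary term of $R_k$. Therefore \eqref{eq:main} says that $2H=F$, where
\begin{equation}\label{eq:F}
F=(h_1+\dots+h_N)V+\sum_{I\text{ short}}F_I,\qquad
F_I=\sum_j(-1)^jZ_{j+|I|-1}(\mu_I)\,W_j(\mu^I).
\end{equation}
The last sum is over $j\ge0$ if $I\ne\varnothing$, and over $j\ge2$ if $I=\varnothing$.

\begin{corollary}
If the weights are rational with denominator $d$, then $H(\mu)$ is a linear combination, with algebraic coefficients, of $1$, the logarithms of the primes dividing $d$, and the numbers $L'(-k,\chi)$. Here $0\le k\le N$, and $\chi$ is a Dirichlet character of modulus dividing $d$ with $\chi(-1)=(-1)^{k+1}$.
\end{corollary}

\begin{proof}
The numbers $W_j$ are rational. For a reduced fraction $x=b/e$ we have
\[
\zeta(s,x)=\frac{e^s}{\varphi(e)}\sum_{\chi\bmod e}\bar\chi(b)L(s,\chi).
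\]
Only characters of the stated parity survive in $\zeta(s,x)-(-1)^k\zeta(s,1-x)$.
\end{proof}

\subsection{Curves and surfaces}
For $n=4$ there are three short pairs, and
\[
2H=V\Big(1+\sum_iZ_0(\mu_i)\Big)+Z_1(0)-\sum_iZ_1(\mu_i)+\sum_{\{i,j\}\text{ short}}Z_1(\mu_i+\mu_j).
\]
For the Legendre family all $\mu_i$ equal $\frac12$, and $V=\frac12$. We get
\[
H=6\Big(\zeta'(-1)+\frac12\zeta(-1)\Big)+\frac16\log2 .
\]
The first term is the number of Bost and K\"uhn for $\Gamma(2)$. The second reflects the choice of model at the prime $2$.

For the Picard curves $\mu=(\frac13,\frac13,\frac13,\frac13,\frac23)$, $L=\frac13\psi_5$ and $V=\frac19$. Formula \eqref{eq:F} gives
\[
2H=\tfrac5{18}+\tfrac13Z_0(\tfrac13)+Z_1(0)-Z_1(\tfrac13)+9Z_2(\tfrac13).
\]
In terms of the nontrivial character $\chi$ modulo $3$, this becomes
\[
\frac{2H}V=\frac{L'(0,\chi)}{L(0,\chi)}-2\frac{\zeta'(-1)}{\zeta(-1)}-2\frac{L'(-2,\chi)}{L(-2,\chi)}-\frac52-\frac34\log3,
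\]
which has the form known for unitary Shimura varieties \cite{BH}.

The weights $\frac1{15}(4,6,6,6,8)$ give a compact non-arithmetic quotient of the two-dimensional ball \cite{DM}. Writing $Z_k[m]$ for $Z_k(m/15)$, we find
\begin{align*}
2H={}&\tfrac{37}{225}\big(\tfrac52+Z_0[4]+3Z_0[6]+Z_0[8]\big)\\
&+Z_1[0]+\tfrac1{15}\big(15Z_1[10]+12Z_1[12]+3Z_1[14]-11Z_1[4]-27Z_1[6]-7Z_1[8]\big)\\
&+Z_2[4]+3Z_2[6]+Z_2[8]-3Z_2[10]-4Z_2[12]-3Z_2[14].
\end{align*}

\section{The arithmetic Hodge divisor}

\subsection{Arithmetic intersection numbers}
We use the standard theory for continuous metrics \cite{Z,Mo,CT}. An arithmetic divisor on a smooth projective scheme over $\Z$ of relative dimension $N$ is a pair $(D,g)$. Here $D=\sum d_EE$ is a divisor with real coefficients, and $u=g+\sum d_E\log|t_E|$ is continuous on the complex points, for local equations $t_E$. The pair is \emph{semipositive} if these potentials $u$ are plurisubharmonic. Its curvature is $\frac i\pi\partial\bar\partial u$. Products of curvatures are taken in the sense of \cite{BT}. They put no mass on proper subvarieties, and they are weakly continuous under uniform convergence of potentials.

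The intersection number of $N+1$ arithmetic divisors is defined when all but one are linear combinations of smooth and semipositive ones. It is symmetric and multilinear, satisfies the projection formula, and vanishes if one factor is principal, that is, of the form $(\operatorname{div}f,-\log|f|)$. The product of $N$ factors with $(0,f)$ is the integral of $f$ against the product of their curvatures. If $\Lb$ is semipositive with curvature $\omega$, the \emph{induction formula} reads
\begin{equation}\label{eq:ind}
\Lb^{\,N}\cdot(D,g)=\sum_Ed_E\,(\Lb|_E)^N+\int g\,\omega^N .
\end{equation}

Under a M\"obius transformation $\phi$, the number $|z_{ij}|^2$ is multiplied by $|\phi'(z_i)\phi'(z_j)|$, and $A_\mu$ by $\prod|\phi'(z_i)|^{-\mu_i}$. So the function $g$ of Section~1.1 is invariant. Two choices of $a$ change $(D,g)$ by a real combination of principal divisors of cross-ratios. Thus $\Lb_\mu$ is well defined.

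\subsection{Charts at the boundary}\label{charts}
Take a point of $\M_{0;n}(\C)$ and choose a \emph{base component} of its curve. On nearby curves use a coordinate that restricts to a coordinate on the base component, is finite at all marked points, and is constant at three marked points $p,q,r$ with distinct limits. Label each node by the set $J$ of marked points that it separates from the base component. Let $t_J$ be a local equation of the corresponding divisor, and put $T_J=-\log|t_J|>0$. Then $z_{ij}$ is a unit times $\prod_{J\ni i,j}t_J$.

The set $J$ has $|J|-1$ independent differences, each scaled by $t_J$. Hence $dm$ is $\prod|t_J|^{2(|J|-2)}$ times a smooth positive measure. Since $\sum_{\{i,j\}\subset J}(\mu_i+\mu_j)=(|J|-1)\mu_J$, Lemma~\ref{jac} gives
\begin{equation}\label{eq:dens}
\omega^N\le C\,A_\mu^{-N-1}\exp\Big(-2\sum_J(|J|-1)(1-\mu_J)T_J\Big)\,d\sigma .
\end{equation}
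Here $d\sigma$ is Lebesgue measure in the variables $T_J$, $\arg t_J$ and the remaining coordinates. The constant is uniform while the weights stay away from $0$ and $1$.

\begin{lemma}\label{green}
For generic $\mu$, the pair $(D,g)$ is a semipositive arithmetic divisor with curvature $\omega$. If $a$ is an affine function of $\mu$, then its local potentials are $C^1$ functions of $\mu$, with values in the space of continuous functions.
\end{lemma}

\begin{proof}
Orient each edge of the dual tree from its short side to its long side, and take a sink as the base component. Then all sets $J$ are short, and the potential is $-\frac12\log A_\mu$ plus a smooth function that is affine in $\mu$.

Every group $J$ of colliding points has $\mu_J<1$, and
\[
\prod_{i\in J}|w-z_i|^{-2\mu_i}\le\sum_{i\in J}|w-z_i|^{-2\mu_J}.
\]
Hence the integrand of $A_\mu$ and its derivatives in $\mu$ are uniformly integrable. So $A_\mu$ is positive, and it is jointly continuous in $(z,\mu)$ together with these derivatives. The potential is plurisubharmonic away from the boundary by \eqref{eq:periods}, and therefore everywhere.
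\end{proof}

\subsection{Restriction to the boundary}

\begin{lemma}\label{restr}
The restriction of $\Lb_\mu$ to $\delta_I$ is the pull-back of $\Lb_{\mu^I}$ from $\M_{0;I^c\cup\bullet}$. Consequently,
\begin{equation}\label{eq:Hrec}
H(\mu)=\sum_{\{i,j\}\text{ short}}a_{ij}H(\mu^{ij})+\int g\,\omega^N .
\end{equation}
\end{lemma}

\begin{proof}
Choose an array $a'$ for $\mu^I$. Put $a_{ij}=0$ for $i,j\in I$, put $a_{ij}=a'_{\bullet j}\,\mu_i/\mu_I$ for $i\in I$, $j\notin I$, and put $a_{ij}=a'_{ij}$ for $i,j\notin I$. Then $D$ does not contain $\delta_I$. By the continuity of $A_\mu$, the function $g$ restricts to the Green function defined by $\mu^I$ and $a'$. The two divisors on $\delta_I$ have no components in fibers over primes, so they agree as well.

By the projection formula, $(\Lb_\mu|_{\delta_I})^N$ equals $H(\mu^I)$ if $|I|=2$, and vanishes if $|I|>2$. Now apply \eqref{eq:ind}.
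\end{proof}

We also need an expression for the class $L$. Let $\nu$ be weights with a distinguished point $\bullet$. For $i,j\ne\bullet$ we have the standard relation
\begin{equation}\label{eq:psi}
\psi_\bullet=\sum_{J\ni i,j,\ J\not\ni\bullet}\delta_J ,
\end{equation}
where $\delta_J=\delta_{J^c}$ denotes the boundary divisor separating $J$ from its complement. Multiply it by $a_{ij}$ and sum over such pairs. These $a_{ij}$ add up to $1-\nu_\bullet$, and $a_J-a_{J^c}=\nu_J-1$. Therefore
\begin{equation}\label{eq:L}
L=(1-\nu_\bullet)\,\psi_\bullet-\sum_{J\not\ni\bullet,\ J\text{ long}}(\nu_J-1)\,\delta_J .
\end{equation}
This holds for $\nu_\bullet=0$ too. It shows that $L$ extends continuously to all weights. Since $\nu_J-1\le1-\nu_\bullet$, it also shows that $L=O(\varepsilon)$ whenever one of the weights equals $1-\varepsilon$.

\section{Variation of the weights}

In this section $n\ge4$. We write $\sum'$ for the sum over short pairs $\{i,j\}$, and $\mu_{ij}=\mu_i+\mu_j$. Differentials are taken on the hyperplane $\sum\mu_i=2$.

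\subsection{An arithmetic Schl\"afli formula}

\begin{theorem}\label{schlafli}
In each chamber,
\begin{align}
dV&=\frac N{N+1}{\sum}'\,V(\mu^{ij})\,d\mu_{ij},\label{eq:dV}\\
2\,dH&=2{\sum}'\,H(\mu^{ij})\,d\mu_{ij}+dV+V\,dR_0 .\label{eq:dH}
\end{align}
\end{theorem}

\begin{proof}
Take
\[
a_{ij}=\frac{\mu_{ij}}{n-2}-\frac2{(n-1)(n-2)},
\]
so that $(N+1)\,da_{ij}=d\mu_{ij}$. By Lemma~\ref{restr}, the number $L^{N-1}\delta_I$ equals $V(\mu^I)$ for $|I|=2$, and vanishes for $|I|>2$. So $dV=NL^{N-1}dL$ is \eqref{eq:dV}.

Fix smooth Green functions for the $\delta_I$, and write $\Lb_\mu=\sum a_I\overline\delta_I+(0,u_\mu)$. By Lemma~\ref{green}, $u_\mu$ is a $C^1$ function of $\mu$ in the uniform norm. We have
\[
H(\mu')-H(\mu)=\sum_{k=0}^N\Lb_{\mu'}^{\,k}\,\Lb_\mu^{\,N-k}\cdot(\Lb_{\mu'}-\Lb_\mu).
\]
As $\mu'\to\mu$, the mixed curvature measures tend weakly to $\omega^N$. By a telescoping sum of the same kind, $\Lb_{\mu'}^{\,k}\Lb_\mu^{\,N-k}\overline\delta_I$ tends to $\Lb_\mu^{\,N}\overline\delta_I$. Hence $H$ is differentiable, and
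\[
dH=(N+1)\Big(\sum_Ida_I\ \Lb_\mu^{\,N}\cdot\overline\delta_I+\int du_\mu\ \omega^N\Big).
\]
By \eqref{eq:ind} and Lemma~\ref{restr}, this is
\begin{equation}\label{eq:dH1}
dH={\sum}'\,H(\mu^{ij})\,d\mu_{ij}+(N+1)\int dg\ \omega^N ,
\end{equation}
where $dg$ is the differential in $\mu$ at a fixed configuration.

For our choice of $a$, Lemma~\ref{jac} takes the form
\[
\omega^N=N!\,\exp\big(2(N+1)g-R_0\big)\prod_{i<j}|z_{ij}|^{-4/(n-1)}\,dm ,
\]
and only the exponential depends on $\mu$. We may differentiate $V=\int\omega^N$ under the integral sign. Indeed, in the charts of Lemma~\ref{green} we have $dg=O(1+\sum T_J)$, while \eqref{eq:dens} decays exponentially in all $T_J$, locally uniformly in $\mu$. Thus
\[
dV=2(N+1)\int dg\ \omega^N-V\,dR_0 .
\]
Substituting this into \eqref{eq:dH1} gives \eqref{eq:dH}.
\end{proof}

\subsection{Crossing a wall}

\begin{lemma}\label{wall}
Let $\mu^0$ lie on exactly one wall $\mu_I=\mu_{I^c}=1$. Then $H(\mu)$ has a finite limit as generic $\mu$ tends to $\mu^0$, and this limit is the same from both sides.
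\end{lemma}

\begin{proof}
We use induction on $n$. For $n=3$ there are no walls, and $H$ is continuous.

Some cross-ratio has nonzero order along $\delta_I$. Adding a multiple of its array to $a$, we can choose $a$ continuous near $\mu^0$ with $a_I=\max(0,\mu_I-1)$. Since $a_I-a_{I^c}=\mu_I-1$, the divisor $\delta_I$ does not occur in $D$ on either side of the wall. So in \eqref{eq:Hrec} only pairs different from $I$ and $I^c$ contribute. Their terms have two-sided limits by Theorem~\ref{schlafli} and the induction hypothesis.

The form $g\,\omega^N$ depends continuously on $\mu$ at each point of $\Mo_{0;n}$. It remains to dominate it. Near points outside $\delta_I$, the charts of Lemma~\ref{green} serve for all $\mu$ near $\mu^0$, and \eqref{eq:dens} suffices.

Consider a point of $\delta_I$. By symmetry we may assume $\varepsilon=1-\mu_I>0$. Take as base the component on the side of $I^c$ that contains the node. Every $J\ne I$ is then a proper subset of $I$ or of $I^c$, so $\mu_J$ is bounded away from $1$. Put $T=T_I$. Split the integral $A_\mu$ into three parts: a disc of radius $C|t_I|$ containing the points of $I$, the exterior of a small fixed disc around them, and the annulus in between. The first two parts are bounded, and the second is bounded below. Hence, uniformly in $\mu$,
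\[
A_\mu\asymp1+\int_0^Te^{-2\varepsilon s}\,ds\asymp\min(1+T,\varepsilon^{-1}).
\]
Since $\varepsilon^{N+1}e^{-2\varepsilon T}=O((1+T)^{-N-1})$, the estimate \eqref{eq:dens} gives
\[
\omega^N\le C(1+T)^{-N-1}\exp\Big(-c\sum_{J\ne I}T_J\Big)d\sigma ,\qquad c>0 .
\]
Also $|g|\le C\big(1+\log(1+T)+\sum_{J\ne I}T_J\big)$, because $a_I=0$. The product is integrable, as $N\ge1$.
\end{proof}

\subsection{The initial condition}
For small $\varepsilon>0$, let $\mu(\varepsilon)$ be the weights with $\mu_n=1-\varepsilon$ and $\mu_i=(1+\varepsilon)/(n-1)$ for $i<n$.

\begin{lemma}\label{init}
$H(\mu(\varepsilon))\to0$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
All proper subsets of $\{1,\dots,n-1\}$ are short, so $L=\varepsilon\psi_n$ by \eqref{eq:L}. Put $z_n=\infty$ and omit the factors that contain $z_n$. The differences $z_{ij}$, $i,j<n$, generate the line bundle $\psi_n$ over $\Z$. The norm $\max|z_{ij}|$ gives this bundle a semipositive metric; call the result $\overline\psi$. Then $\Lb_\mu=\varepsilon\overline\psi+(0,f)$, where $f$ is the value of $-\frac12\log A_\mu$ on the configuration rescaled so that $\max|z_{ij}|=1$.

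For such configurations $c\le A_\mu\le C/\varepsilon$, so $\sup|f|=O(\log(1/\varepsilon))$. Both $\Lb_\mu$ and $\varepsilon\overline\psi$ are semipositive, and their mixed curvature measures have mass $\varepsilon^N$. Therefore
\[
\big|H-\varepsilon^{N+1}\overline\psi^{\,N+1}\big|\le(N+1)\,\varepsilon^N\sup|f|\to0 .\qedhere
\]
\end{proof}

\section{Tautological integrals}

\subsection{The differential equation}
The identities $\partial_x\zeta(s,x)=-s\zeta(s+1,x)$ and $\zeta(-k,1-x)=(-1)^{k+1}\zeta(-k,x)$ give
\begin{equation}\label{eq:Z}
\frac{dZ_k}{dx}=kZ_{k-1}\quad(k\ge1),\qquad Z_k(1-x)=(-1)^{k+1}Z_k(x).
\end{equation}
For $k\ge1$ we have $Z_k(0)=Z_k(1)$, and this number vanishes if $k$ is even.

\begin{lemma}\label{dW}
In each chamber of weights $\nu=(\nu_\bullet,\nu_1,\dots,\nu_{M+2})$, and also along its face $\nu_\bullet=0$,
\[
dW_j(\nu)=(j+1)W_{j+1}(\nu)\,d\nu_\bullet+\sum_{\{p,q\}\not\ni\bullet,\ \text{short}}W_j(\nu^{pq})\,d\nu_{pq}.
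\]
\end{lemma}

\begin{proof}
For $j\ge M$ both sides vanish. Let $j<M$, and denote the last sum by $S$. For $J\not\ni\bullet$ put $[J]=\int\psi_\bullet^{\,j}L^{M-j-1}\delta_J$.

On $\delta_J$ the class $\psi_\bullet$ comes from the factor containing $\bullet$. If $J$ is short, then so does $L$. Thus $[J]=W_j(\nu^J)$ for $|J|=2$, and $[J]=0$ for $|J|>2$. If $J$ is long, then $L$ comes from the other factor, which has dimension $|J|-2$. Thus $[J]=0$ unless $|J|-1=M-j$.

Multiply \eqref{eq:psi} for the pair $\{p,q\}$ by $d\nu_{pq}$, and sum over all pairs not containing $\bullet$. This gives
\[
-(M+1)\psi_\bullet\,d\nu_\bullet=\sum_{J\not\ni\bullet}(|J|-1)\,\delta_J\,d\nu_J .
\]
Intersecting with $\psi_\bullet^{\,j}L^{M-j-1}$, we obtain
\[
-(M+1)W_{j+1}\,d\nu_\bullet=S+(M-j)\sum_{J\text{ long}}[J]\,d\nu_J .
\]
On the other hand, \eqref{eq:L} gives
\[
dW_j=-(M-j)W_{j+1}\,d\nu_\bullet-(M-j)\sum_{J\text{ long}}[J]\,d\nu_J .
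\]
Eliminating the sum over long sets proves the lemma.
\end{proof}

\begin{lemma}\label{dF}
For $n\ge4$, in each chamber,
\[
dF={\sum}'F(\mu^{ij})\,d\mu_{ij}+dV+V\,dR_0 .
\]
\end{lemma}

\begin{proof}
Put $c_N=h_1+\dots+h_N=(N+1)(h_{N+1}-1)$. Then $c_N-\frac{N+1}Nc_{N-1}=1$, so by \eqref{eq:dV}
\begin{equation}\label{eq:const}
c_N\,dV={\sum}'c_{N-1}V(\mu^{ij})\,d\mu_{ij}+dV .
\end{equation}

Let $I$ be short, with $|I|=s$. By Lemma~\ref{dW},
\[
dF_I=G_I\,d\mu_I+\sum_{\{p,q\}\subset I^c,\ \text{short}}F_I(\mu^{pq})\,d\mu_{pq},
\]
where the first term is absent for $s=0$, and otherwise
\[
G_I=\sum_{j\ge0}(-1)^j\Big(Z'_{j+s-1}(\mu_I)\,W_j(\mu^I)+(j+1)Z_{j+s-1}(\mu_I)\,W_{j+1}(\mu^I)\Big).
\]
Here $Z'_k=dZ_k/dx$. If $I=\{i\}$, then by \eqref{eq:Z} the sum telescopes to $Z_0'(\mu_i)V$. These terms add up to $V\,dR_0$. If $s\ge2$, we get instead
\[
G_I=(s-1)\sum_{j\ge0}(-1)^jZ_{j+s-2}(\mu_I)\,W_j(\mu^I).
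\]
For every pair $\{p,q\}\subset I$, the last sum is the term of $F(\mu^{pq})$ indexed by the image of $I$. All such pairs are short, and $\sum_{\{p,q\}\subset I}d\mu_{pq}=(s-1)\,d\mu_I$.

The short sets for $\mu^{pq}$ correspond exactly to the short sets for $\mu$ that contain both or neither of $p$ and $q$. Summing over $I$ and adding \eqref{eq:const} proves the lemma.
\end{proof}

\subsection{Walls and the initial condition}

\begin{lemma}\label{Fcont}
For $n\ge4$, the function $F$ extends continuously to all weights, and $F(\mu(\varepsilon))\to0$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:L}, the function $V$ is continuous, and $F_I$ is continuous on the region $\mu_I<1$. Suppose that one of the weights of $\mu^I$ tends to $1$. Then the corresponding class $L$ tends to zero linearly, so only the top term $j=N+1-|I|$ of $F_I$ survives. The logarithmic growth of $Z_0$ does no harm, because $Z_0$ occurs only multiplied by $L^N$. Thus
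\begin{equation}\label{eq:lim}
F_I-(-1)^{N+1-|I|}Z_N(\mu_I)\to0 .
\end{equation}

On crossing the wall $\mu_I=1$, the term $F_I$ is replaced by $F_{I^c}$. By \eqref{eq:lim}, their limits are $(-1)^{N+1-|I|}Z_N(1)$ and $(-1)^{|I|}Z_N(1)$. These are equal, since $Z_N(1)=0$ for even $N$. This proves continuity.

For $\mu(\varepsilon)$, the short sets are $\{n\}$ and the proper subsets of $E=\{1,\dots,n-1\}$. Relation \eqref{eq:lim} applies to all of them, and $V\to0$. The set $\{n\}$ contributes $(-1)^NZ_N(1)=-Z_N(1)$ in the limit. This equals $(-1)^{N+1-|E|}Z_N(1)$. Hence
\[
\lim F=\sum_{I\subset E}(-1)^{N+1-|I|}Z_N\Big(\frac{|I|}{|E|}\Big).
\]
Since $|E|=N+2$, the terms of $I$ and $E\setminus I$ cancel by \eqref{eq:Z}.
\end{proof}

\subsection{End of the proof}
We show that $2H=F$ by induction on $n$. For $n=3$, the case $N=0$ of Lemma~\ref{jac} gives $2H=2g=R_0=F$.

Let $n\ge4$. By Theorem~\ref{schlafli}, Lemma~\ref{dF} and the induction hypothesis, $2H-F$ is constant in each chamber. Any two chambers are joined by a path that crosses one wall at a time. By Lemmas~\ref{wall} and~\ref{Fcont}, the constant is therefore the same in all chambers. By Lemmas~\ref{init} and~\ref{Fcont}, it is zero. This proves Theorem~\ref{main}.\qed

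\section*{Appendix: Local study of the period mapping}

We prove Lemma~\ref{jac} by induction on $n$. Both sides are M\"obius invariant, so we are free to choose the three fixed points. Note that $e^{-R_0}=\prod_i\gamma(1-\mu_i)$. For $n=3$ the lemma is the complex beta integral
\begin{equation}\label{eq:beta}
\frac1\pi\int_\C|x|^{2a-2}|1-x|^{2b-2}\,d^2x=\gamma(a)\gamma(b)\gamma(1-a-b).
\end{equation}

Let $n\ge4$. Let $\partial_1,\dots,\partial_N$ be the derivatives in the moving points, let $\partial_0$ be the identity operator, and put
\[
\Delta_\mu=(-1)^N\det(\partial_a\bar\partial_bA_\mu)_{a,b=0}^N .
\]
Then $\omega^N=N!\,\Delta_\mu A_\mu^{-N-1}\prod(d^2z_i/\pi)$. So we must show that the invariant function
\[
Q_\mu=\Delta_\mu\,|z_{pq}z_{qr}z_{rp}|^{-2}\prod_{i<j}|z_{ij}|^{2(\mu_i+\mu_j)}
\]
equals $\prod\gamma(1-\mu_i)$. By \eqref{eq:periods}, $\Delta_\mu=|\det(\partial_af_b)|^2$, and this determinant does not vanish. Hence $\log Q_\mu$ is pluriharmonic on $\Mo_{0;n}$.

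Let $X$ be the quotient by $PGL_2(\C)$ of the space of configurations in which only short sets of points coincide. For generic $\mu$ it is a compact connected complex manifold \cite{DM}. Outside a subset of codimension two, $X\setminus\Mo_{0;n}$ consists of the configurations in which exactly one short pair collides. It is enough to show that $Q_\mu$ tends to $\prod\gamma(1-\mu_i)$ at such points. Indeed, $\log Q_\mu$ then extends to a pluriharmonic function on $X$, which must be constant.

Let the pair be $\{1,2\}$, with $z_2=0$ one of the fixed points and $z_1=t$ moving. Put $\beta=1-\mu_1-\mu_2\in(0,1)$. We claim that near $t=0$
\begin{equation}\label{eq:exp}
A_\mu=P+|t|^{2\beta}B,
\end{equation}
where $P$ and $B$ are real analytic in all variables, and
\[
P|_{t=0}=A_{\mu^{12}},\qquad B|_{t=0}=\gamma(1-\mu_1)\gamma(1-\mu_2)\gamma(-\beta)\prod_{l>2}|z_l|^{-2\mu_l}.
\]
The integral outside a small fixed disc $|w|<\rho$ is real analytic. Inside the disc, expand $\prod_{l>2}|w-z_l|^{-2\mu_l}$ in powers of $w$ and $\bar w$. Write each resulting integral as the integral over $\C$ minus the integral over $|w|>\rho$, both defined by analytic continuation in $\beta$. There are no poles, since $\beta\notin\Z$. The second integral is a power series in $t$ and $\bar t$. After the substitution $w=tx$, the first is $|t|^{2\beta}$ times a monomial, and its leading coefficient is given by \eqref{eq:beta}. This proves \eqref{eq:exp}.

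In the matrix defining $\Delta_\mu$, the entry $\partial_t\bar\partial_tA_\mu$ is asymptotic to $\beta^2|t|^{2\beta-2}B$. The other entries of its row and column are $O(1+|t|^{2\beta-1})$, so a product of two of them is $o(|t|^{2\beta-2})$. The remaining entries tend to those for $\mu^{12}$. Since $\beta^2\gamma(-\beta)=-1/\gamma(\beta)$, we get
\[
\lim_{t\to0}|t|^{2(\mu_1+\mu_2)}\Delta_\mu=\frac{\gamma(1-\mu_1)\gamma(1-\mu_2)}{\gamma(1-\mu_1-\mu_2)}\ \Delta_{\mu^{12}}\prod_{l>2}|z_l|^{-2\mu_l}.
\]
Finally, $(\mu_1+\mu_l)+(\mu_2+\mu_l)-\mu_l=\mu_1+\mu_2+\mu_l$. Therefore
\[
\lim_{t\to0}Q_\mu=\frac{\gamma(1-\mu_1)\gamma(1-\mu_2)}{\gamma(1-\mu_1-\mu_2)}\,Q_{\mu^{12}},
\]
which equals $\prod_i\gamma(1-\mu_i)$ by the induction hypothesis.\qed

\end{document}
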